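# Asymptotic stability of Gross–Pitaevskii vortices in the energy space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the vortex of each degree $n\ge1$ of the planar Gross–Pitaevskii equation is asymptotically stable under small equivariant perturbations in the energy space. For the degree-one vortex we also treat small perturbations with no symmetry. Modulo phase and translation, the solution then converges locally to the vortex outside a sparse set of times, whose measure in $[-T,T]$ is bounded by a small power of $T$. The proof adapts the virial and Darboux method of Kowalczyk and Monreal. It also shows that the linearization at the degree-one vortex has no embedded eigenvalue in any angular mode.

## 1. Introduction

The equation
$$i\psi_t+\Delta\psi+(1-|\psi|^2)\psi=0,\qquad (t,x)\in\mathbb R\times\mathbb R^2,\tag{GP}$$
has, for each $n\geq1$, a stationary vortex $V=V_n=\rho(r)e^{in\theta}$ with $\rho(0)=0$ and $\rho(\infty)=1$.

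### Previous results

Linear stability of $V_1$ is due to Mironescu [M], Weinstein–Xin [WX] and del Pino–Felmer–Kowalczyk [dPFK]. The best nonlinear result is the orbital stability of $V_1$, proved by Gravejat, Pacherie and Smets [GPS], who list asymptotic stability as an open problem.

As a step towards that problem, Collot–Germain–Pacherie [CGP] and Lührmann–Schlag–Shahshahani [LSS] analyzed the *linearized* flow in the *equivariant* class. In that class, [CGP] exclude embedded eigenvalues and prove dispersive estimates. They defer the nonlinear problem to future work.

Asymptotic stability is known for one-dimensional dark solitons [BGS, GS, HM], and has recently been proved for the vortex of the abelian Yang–Mills–Higgs model [LPPSS]. To my knowledge, no nonlinear decay result near a vortex of (GP) was known, with or without symmetry.

### New results

For $u\in H^1_{\rm loc}(\mathbb R^2)$ put
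$$e[u]=\mathbf 1_{r<2}\big(|\nabla(u-V)|^2+|u-V|^2\big)+\mathbf 1_{r>1}\big(|\nabla(u/V)|^2+(|u/V|^2-1)^2\big),\qquad \mathsf d(u)^2=\int e[u].$$
We have $\mathsf d(V+v)\lesssim\|v\|_{H^1}$ for small $v$. For $n=1$, $\mathsf d$ is equivalent near $V$ to the energy distance of [GPS] (see §2). A function is *equivariant* if it has the form $f(r)e^{in\theta}$. Below, $\psi$ is the global solution with datum $\psi_0$, recalled in §2.

**Theorem 1 (equivariant data, every degree).** *Let $n\ge1$. There are $\delta_0,C>0$ such that the following holds. If $\psi_0$ is equivariant and $\mathsf d(\psi_0)\le\delta_0$, there is $\gamma\in C^1(\mathbb R)$ such that $u=e^{-i\gamma}\psi$ satisfies*
$$\sup_t\mathsf d(u(t))^2+\int_{\mathbb R}\dot\gamma^2\,dt+\sup_{R\ge1}\frac1R\int_{\mathbb R}\int_{B_R}e[u]\,dx\,dt\le C\,\mathsf d(\psi_0)^2 .$$
*As $t\to\pm\infty$, $u(t)\to V_n$ weakly in $H^1_{\rm loc}$ and strongly in $H^\alpha_{\rm loc}$ for all $\alpha<1$. Moreover $\dot\gamma(t)\to0$, and $|\psi(t)|^2-|V_n|^2\to0$ in $L^p(\mathbb R^2)$ for $2<p<\infty$.*

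**Theorem 2 (no symmetry).** *Let $n=1$ and $0<\sigma<1/2$. There are $\delta_0,C>0$, depending on $\sigma$, such that the following holds. If $\mathsf d(\psi_0)\le\delta_0$, there are $C^1$ functions $\gamma,q$ such that $u=e^{-i\gamma(t)}\psi(t,\cdot+q(t))$ satisfies $\sup_t\mathsf d(u(t))\le C\mathsf d(\psi_0)$ and*
$$\frac1R\int_{t_0}^{t_0+T}\!\!\int_{B_R}e[u]\,dx\,dt\le C\Big(1+\frac TR\Big)^{\sigma}\mathsf d(\psi_0)^2\qquad(R\ge1,\ T>0,\ t_0\in\mathbb R).$$
*There is a set $\mathcal B\subset\mathbb R$ with $|\mathcal B\cap[-T,T]|\le CT^{2\sigma}$ for $T\ge1$, such that for every $R$*
$$\|u(t)-V_1\|_{H^1(B_R)}\le C_R\,\mathsf d(\psi_0)\langle t\rangle^{-\sigma/2}\qquad(t\notin\mathcal B).$$
*Finally, $|q(t)-q(0)|\le C\mathsf d(\psi_0)\langle t\rangle^{(1+\sigma)/2}$ for all $t$.*

Theorem 1 settles local asymptotic stability in the equivariant class, with no decay or regularity assumption beyond the energy space. Without symmetry, Theorem 2 falls short of convergence along all times: I do not remove the set $\mathcal B$. Neither theorem asserts that $\gamma$ or $q$ converges.

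### Method

Kowalczyk and Monreal [KM], following [KMM], use a large-scale virial estimate to reduce stability to a bound on a local norm. They also use a Darboux transformation to replace a zero mode by a repulsive potential, and they exploit this even though the potential decays only like $r^{-2}$.

The same mechanism is present here. At low frequency, the radial phase is governed by $-\partial_r^2-\frac1{4r^2}$. This operator is attractive, and it is resonant because of phase invariance. Its Darboux partner $-\partial_r^2+\frac3{4r^2}$ is repulsive. We therefore build the virial from the transformed variables $\partial_r(\text{phase})$ and $(\partial_r+\frac1r)^{-1}(\text{density})$; see §3. The remaining local norm is controlled by a linear Liouville theorem (§4) and a compactness argument in the spirit of Mourre theory (§5).

## 2. Preliminaries

We call the settings of Theorems 1 and 2 cases (E) and (G). In case (E), set $\sigma=1/4$, $q=0$, $\iota=0$ and $\mathcal Z=\mathbb R\,iV$. In case (G), set $\iota=1$ and $\mathcal Z=\operatorname{span}_{\mathbb R}\{iV,\partial_1V,\partial_2V\}$. Constants may depend on $n$ and $\sigma$.

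We write $f^\circ$ for the angular mean of $f$, and $f^\perp=f-f^\circ$. Fix a radial $\chi\in C_c^\infty(B_1)$ with $\chi\geq0$ and $\int\chi=1$.

We use these standard facts [CEQ, HH]. The function $V$ is smooth, $\rho'>0$ for $r>0$, and $\rho/r^n$ has a positive limit at $0$. At infinity,
$$\rho'\sim n^2r^{-3},\qquad \partial_r^j(1-\rho)=O(r^{-2-j}).$$
By Poincaré's inequality,
$$\|u-V\|^2_{H^1(B_R)}\le C_R\int_{B_R}e[u]\qquad(R\ge2).\tag{2.1}$$

### A smooth phase

The next decomposition is a local version of Gérard's [G]. It allows $u$ to have zeros far from the vortex.

**Lemma 3.** *Let $\mathsf d(u)\le\delta$ with $\delta$ small, let $\gamma\in\mathbb R$, and set*
$$w=e^{i\gamma}u/V,\qquad\eta=|w|^2-1,\qquad m(x)=\Big(\int_{B_2(x)}e[u]\Big)^{1/2}\quad(|x|\ge5).$$
*On $\{r>4\}$, the function $w_*=\chi*w$ equals $|w_*|e^{i\phi}$ with $\phi$ smooth and single-valued. If $w=e^{i\phi}(1+z)$, then for all $j$ and all $p<\infty$,*
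$$\|z\|_{H^1(B_1(x))}+\|\nabla\phi\|_{C^j(B_1(x))}+\|\eta\|_{L^p(B_2(x))}\lesssim_{j,p} m(x).$$
*Moreover $m\le\delta$, and $m\lesssim\delta r^{-1/2}$ if $u$ is equivariant.*

*Proof.* Poincaré's inequality and $||w|-1|\le|\eta|$ give a constant $\omega_x$ of modulus one with $\|w-\omega_x\|_{H^1(B_2(x))}\lesssim m(x)$. Hence $\|w_*-\omega_x\|_{C^j(B_1(x))}\lesssim_j m(x)$. The estimates follow from this and the Sobolev embedding.

By (2.1), $e^{-i\gamma}w_*$ is close to $1$ on the circle $r=5$. So $w_*$ has degree zero, and we choose the branch with $\phi-\gamma$ small on that circle.

In the equivariant case $e[u]$ is radial, and there are $\gtrsim r$ disjoint rotated copies of $B_2(x)$. This gives the last bound. ∎

### Orbital stability and modulation

**Lemma 4.** *In both cases there are $C^1$ parameters such that $u=e^{-i\gamma}\psi(t,\cdot+q)=V+\varepsilon$ satisfies, for all $t$,*
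$$\mathsf d(u(t))\le\delta:=C\mathsf d(\psi_0),\qquad \operatorname{Re}\int\chi\,\bar Z\varepsilon=0\quad(Z\in\mathcal Z).\tag{2.2}$$

*Proof in case (G).* The distance of [GPS] is
$$d_E(V,V+v)=\Big(\int|\nabla(v\bar V)|^2+(1-\rho^2)|\nabla v|^2\Big)^{1/2}+\big\||V+v|^2-\rho^2\big\|_{L^2}.$$
It is comparable to $\mathsf d(V+v)$ when either is small. Indeed, both control $\|v\|_{H^1(B_2)}$. For $r>1$, use $v\bar V=\rho^2v/V$ and Hardy's inequality
$$\|r^{-2}f\|_{L^2(r>1)}\lesssim\|\nabla f\|_{L^2(r>1)}+\|f\|_{L^2(1<r<2)}.$$

Propositions 3 and 4 of [GPS] give a unique global solution in $C(\mathbb R;\psi_0+H^1)$. They also give $C^1$ parameters with $d_E(V,u(t))\lesssim d_E(V,\psi_0)$ for all $t$.

The Gram matrix of $\mathcal Z$ with weight $\chi$ is invertible. By the implicit function theorem, a $C^1$ correction of the parameters, of size $O(\mathsf d(\psi_0))$, gives the orthogonality conditions. This correction preserves the bound, because for small arguments
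$$\mathsf d(e^{i\alpha}u(\cdot+y))\lesssim\mathsf d(u)+|\alpha|+|y|.$$
On $B_3$ this follows from (2.1). For $r>3$ it follows from $|\nabla M|+||M|^2-1|\lesssim|y|r^{-2}$, where $M=V(\cdot+y)/V$.

*Proof in case (E).* By Lemma 3, $\psi_0\in U+H^1$ with $U=Ve^{i\tilde\phi}$, where $\tilde\phi$ is smooth and radial and $\nabla\tilde\phi\in H^\infty$. Thus $U$ is bounded, and $\nabla|U|$, $1-|U|^2$ and $\nabla^jU$ $(j\ge2)$ lie in $L^2$.

For such $U$, Béthuel and Smets [BS] prove global well-posedness in $U+H^1$. They also prove conservation of
$$\int\tfrac12|\nabla v|^2-\operatorname{Re}(\bar v\Delta U)+\tfrac14(1-|U+v|^2)^2,\qquad v=\psi-U.$$
Equivariance persists by uniqueness.

Let $e_{GL}(\psi)=\frac12|\nabla\psi|^2+\frac14(1-|\psi|^2)^2$, $w=\psi/V$ and $N=|\psi|^2-\rho^2$. Since $w$ is radial, the equation for $\rho$ gives, as in [LM],
$$e_{GL}(\psi)-e_{GL}(V)=\tfrac12\rho^2|\nabla w|^2+\tfrac14N^2+\tfrac12\operatorname{div}(N\nabla\log\rho).$$
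The last term has no flux at infinity. It has none at the origin either, since equivariant $H^1_{\rm loc}$ functions are continuous and vanish there. Hence $E=\int\rho^2|\nabla w|^2+\frac12N^2$ is conserved.

At $t=0$ we have $E\lesssim\mathsf d(\psi_0)^2$, because $|f|/r\le|\nabla f|$ for equivariant $f$. At every time, $||w(1)|-1|\lesssim E^{1/2}$, and Hardy's inequality gives
$$\int_0^2|w-w(1)|^2r^{2n-1}dr\lesssim\int_0^2|w_r|^2r^{2n+1}dr\lesssim E.$$
Therefore $\inf_\alpha\mathsf d(e^{-i\alpha}\psi(t))\lesssim\mathsf d(\psi_0)$. Now take $\gamma(t)=\arg\int\chi\bar V\psi(t)$. ∎

From now on, $N=|u|^2-\rho^2$. The perturbation solves
$$\varepsilon_t=\mathcal L\varepsilon+Z(t)+\mathcal R,\qquad Z(t)=-i\dot\gamma V+\dot q\cdot\nabla V\in\mathcal Z,\tag{2.3}$$
where
$$\mathcal Lv=i\big(\Delta v+(1-\rho^2)v-2\operatorname{Re}(\bar Vv)V\big),\qquad \mathcal R=-i\dot\gamma\varepsilon+\dot q\cdot\nabla\varepsilon-i(|\varepsilon|^2V+N\varepsilon).$$
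Differentiate the orthogonality conditions in (2.2), and move all spatial derivatives onto $\chi Z$. This gives
$$|\dot\gamma|+|\dot q|\lesssim\|\varepsilon\|_{L^2(B_2)}\le\delta.\tag{2.4}$$

## 3. The nonlinear virial estimate

### Weights

For $A\ge1$ set
$$\tau=(\langle r\rangle/A)^{1/2},\qquad k=\langle r\rangle^{\sigma-1}(1+\tau)^{-2\sigma},\qquad a=rk,\qquad W=\frac k{1+\tau}.$$
The function
$$\nu=-\frac{rk'}k=\frac{r^2}{\langle r\rangle^2}\Big(1-\frac\sigma{1+\tau}\Big)$$
is increasing, with values in $[0,1)$. We have $a'=(1-\nu)k$ and $r^2\Delta k=(\nu^2-r\nu')k$. Also $\log k$, and hence $k$, is a convex function of $1+r^2$. Therefore
$$\sigma W\le a'\le k,\qquad r^2\Delta k\le k,\qquad (k'/r)'\ge0.\tag{3.1}$$
Directly from the definitions,
$$a\le A^\sigma,\qquad |k^{(j)}|\lesssim_j k\langle r\rangle^{-j},\qquad k\le2\langle r\rangle^{1/2}W,\qquad k\le2W+A^{\sigma-1},\qquad \frac{k^2}W\lesssim\langle r\rangle^{-1/2}.\tag{3.2}$$
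For $L\ge10$ define
$$D(t)=\int W\,e[u(t)],\qquad K(t)=\|\varepsilon(t)\|_{L^2(B_{3L})}.$$
All constants below are independent of $A$. In this section they depend on $L$ only when written $C_L$. Note that $D\le\delta^2$ and $\|\varepsilon\|^2_{H^1(B_R)}\le C_RD$.

**Proposition 5.** *There are $L$ and $C_0$ such that, for $\delta$ small, all $A\ge1$, and every time interval $J$,*
$$\int_JD\,dt\le C_0\Big(A^\sigma\delta^2+\iota|J|A^{\sigma-1}\delta^3+\int_JK^2dt\Big).$$

The proof occupies the rest of this section.

### Bookkeeping of errors

Apply Lemma 3 at each time to $w=e^{i\gamma}u/V=\psi(t,\cdot+q)/V$. Write $z=z_1+iz_2$ and define
$$\Theta=\phi+z_2,\qquad \mathbf p=\operatorname{Im}(\bar w\nabla w)-\nabla\Theta=\eta\nabla\phi+\operatorname{Im}(\bar z\nabla z),\qquad \xi(r)=\frac1{2\pi r}\int_{B_r}N.$$
Here $\mathbf p$ is a renormalized momentum. The function $\xi$ is the Darboux variable: $\xi_r+\xi/r=N^\circ$.

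For $r\geq 5$ set
$$h=m+m^\circ+r^{-2}\int_{B_{2r}}|N|,\qquad s=\Big(m+|\dot q|+\frac1r\Big)h+\frac{|\dot q|}r.$$
Then
$$\int_{r>5}h^2\lesssim\delta^2,\qquad\int_{r>5}Wh^2\lesssim D.\tag{3.3}$$
For $m$ and $m^\circ$, this follows from Fubini and Jensen. The last term of $h$ is bounded by a constant times the Hardy–Littlewood maximal function of $N$. Since $W(x)\lesssim W(y)$ for $|y|\le2|x|$, its product with $W^{1/2}$ is bounded in the same way by the maximal function of $W^{1/2}N$. This proves (3.3).

Write $f=O_p(g)$ if $\|f\|_{L^p(B_1(x))}\lesssim g(x)$ for all $|x|\ge L-1$. By Lemma 3 and integration along circles, for every $p<\infty$,
$$\begin{gathered}z,\eta,N=O_p(m),\qquad \nabla z,\nabla w=O_2(m),\qquad\nabla\phi,\nabla^2\phi=O_\infty(m),\qquad \mathbf p=O_1(m^2),\\ \phi^\perp,\xi=O_\infty(rh),\qquad z_2^\perp,\xi_r=O_2(h).\end{gathered}\tag{3.4}$$

Call a function of time *negligible* if its absolute value is at most
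$$C\int_{r>L-1}khs+C_L(KD^{1/2}+\delta D).$$
We write $\simeq$ for equality up to negligible terms. By Fubini, the integral over $\{r>L\}$ of any $O_1(khs)$ term is negligible.

Every negligible term is bounded by
$$CL^{-1/2}D+C_L(KD^{1/2}+\delta D)+C\iota A^{\sigma-1}\delta^3.\tag{3.5}$$
Indeed, (2.4), (3.2) and (3.3) give
$$\int_{r>L-1}\frac{kh^2}r\lesssim L^{-1/2}D,\qquad |\dot q|\int_{r>5}\frac{kh}r\lesssim KD^{1/2}\Big(\int_{r>5}\frac{k^2}{Wr^2}dx\Big)^{1/2}\lesssim KD^{1/2}.$$
It remains to bound $\int k(m+|\dot q|)h^2$. In case (E), $\dot q=0$ and $km\lesssim\delta W$. In case (G), $k(m+|\dot q|)\lesssim\delta(W+A^{\sigma-1})$. This proves (3.5), and it is the only place in this section where the two cases differ.

### Equations

If $v_t=i\Delta v+G$, then
$$\partial_t\operatorname{Im}(\bar v\nabla v)=-2\operatorname{div}\operatorname{Re}(\nabla\bar v\otimes\nabla v)+\tfrac12\nabla\Delta|v|^2+2\operatorname{Im}(\bar G\nabla v)+\nabla\operatorname{Im}(\bar vG).\tag{3.6}$$
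By spatial mollification, this holds in distributions when $v\in C_tH^1_{\rm loc}$ and $G\in C_tL^2_{\rm loc}$.

Dividing (GP) in the moving frame by $V$ gives
$$w_t=i(\Delta w-\eta w)+H,\qquad H=\beta\cdot\nabla w+i\omega w+H_0,$$
where
$$\beta=\dot q-2n\nabla\theta,\qquad\omega=n\dot q\cdot\nabla\theta,\qquad H_0=2i\nabla\log\rho\cdot\nabla w+i(1-\rho^2)\eta w+(\dot q\cdot\nabla\log\rho)w.$$
Thus $H=O_2(s)$ and $H_0=O_2(s/r)$. These two bounds hold on $B_2(x)$ as well.

Since $\phi_t=\operatorname{Im}((\chi*w_t)/w_*)$, we obtain
$$\phi_t=\operatorname{div}\operatorname{Re}(\nabla w_*/w_*)-\chi*\eta+O_\infty(s).$$
The difference between $\chi$ and the Dirac mass is the divergence of an $L^1$ field supported in $B_1$. Also $\eta-N=O_2(m/r^2)$. Hence
$$\phi_t=O_\infty(m+s),\qquad\phi_t=-N+\operatorname{div}O_2(m)+O_2(s).\tag{3.7}$$

Substituting $w=e^{i\phi}(1+z)$ gives the exact equation
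$$(\partial_t-i\Delta)(z_1+i\Theta)=-2\nabla\phi\cdot\nabla z-z\Delta\phi-i(|\nabla\phi|^2+\eta)(1+z)-i\phi_tz+e^{-i\phi}H.\tag{3.8}$$
As $\eta=2z_1+|z|^2$, it follows that
$$\partial_tz_1=-\Delta\Theta+O_2(s),\qquad\Theta_t=\Delta z_1-2z_1+O_2(s).\tag{3.9}$$

Finally, mass conservation on all of $\mathbb R^2$ reads
$$N_t=-\operatorname{div}\mathbf j,\qquad \mathbf j=2\operatorname{Im}(\bar u\nabla u-\bar V\nabla V)-\dot q(|u|^2-1).$$
In particular $\xi_t=-\mathbf j_r^\circ$, where $\mathbf j_r$ is the radial component. In the exterior region,
$$\mathbf j=2\rho^2(\nabla\Theta+\mathbf p)-\beta N+(1-\rho^2)\dot q=2\nabla\Theta+O_1(s).\tag{3.10}$$

### The functional

Let $\zeta=\zeta_0(r/L)$ be a smooth cutoff with $0\le\zeta\le1$, equal to $0$ for $r\le L$ and to $1$ for $r\ge2L$. Put
$$X_0=(1-\zeta)kx,\qquad X=\zeta kx,\qquad b=\zeta a',\qquad c=\tfrac12(\zeta k+\zeta'a).$$
Then $\operatorname{div}X=2c+b$, and $c=k/2$ for $r\ge2L$. The $j$-th derivatives of $b$ and $c$ are $O(kr^{-j})$. Define $I=I_0+I_1+I_2+I_3$ by
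$$I_0=\int X_0\cdot\operatorname{Im}(\bar\varepsilon\nabla\varepsilon),\quad I_1=\int X\cdot\mathbf p,\quad I_2=\int c\,(N\phi^\perp-\xi\phi_r),\quad I_3=-\int b\,z_1z_2.$$
By (3.2)–(3.4), $|I|\le C_LA^\sigma\delta^2$. We use the notation
$$S=\nabla\phi\cdot\nabla\Theta+z_1\phi_t,\qquad \nabla X[v]=\operatorname{Re}\sum_{j,l}\partial_jX_l\,\partial_j\bar v\,\partial_lv.$$

The identities below are first derived with weights truncated at a large radius, and integrated in time. For fixed $A$, the resulting terms are $O_1(C_Ah^2+Ckh|\dot q|/r)$. So dominated convergence removes the truncation.

**Step 1: the core.** On $B_{2L}$, equation (2.3) has the form $\varepsilon_t=i\Delta\varepsilon+G$. By (2.4) and Sobolev, $\|G\|_{L^2(B_{2L})}\le C_L(K+\delta D^{1/2})$. Hence (3.6) gives
$$\dot I_0\simeq2\int\nabla X_0[\varepsilon].\tag{3.11}$$

**Step 2: the momentum.** Apply (3.6) to $w$, and subtract the gradient of the imaginary part of (3.8). All linear terms cancel:
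$$\mathbf p_t=-2\operatorname{div}\operatorname{Re}(\nabla\bar w\otimes\nabla w)+\nabla\Pi+2\operatorname{Im}(\bar H\nabla w),$$
$$\Pi=S+\operatorname{div}\big(\tfrac12\nabla|z|^2+z_2\nabla\phi\big)+z_1|\nabla\phi|^2-\tfrac12\eta|z|^2+\operatorname{Im}(\bar ze^{-i\phi}H).$$
Thus $\Pi=S+\operatorname{div}O_1(m^2)+O_1(ms)$, and only $S$ contributes a non-negligible term.

Since $\mathbf p$ and $\operatorname{Im}(\bar w\nabla w)$ have the same curl,
$$2\operatorname{Im}(\bar H\partial_jw)=\sum_l\beta_l(\partial_l\mathbf p_j-\partial_j\mathbf p_l)-\omega\,\partial_j\eta+O_1(ms/r).$$
Pair this with $X$ and integrate by parts. The result is negligible, because
$$|\nabla(X\otimes\beta)|\lesssim k(|\dot q|+1/r),\qquad|\operatorname{div}(\omega X)|\lesssim k|\dot q|/r.$$
Therefore
$$\dot I_1\simeq\int2\nabla X[w]-(2c+b)S.\tag{3.12}$$

**Step 3: the Darboux term.** Use $N_t=-\operatorname{div}\mathbf j$, $\xi_t=-\mathbf j_r^\circ$ and $\xi_r+\xi/r=N^\circ$. These give the exact identity
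$$\dot I_2=\int c\,(\mathbf j\cdot\nabla\phi+N\phi_t)+\int c'\,\mathbf j_r\phi^\perp+\int c'\xi\phi_t.$$
We have $N-2z_1=O_1(m^2+m/r^2)$. By (3.7) and (3.10), the first integral is therefore $\simeq\int2cS$. By (3.4) and (3.10), the second satisfies
$$\int c'\,\mathbf j_r\phi^\perp\simeq2\int c'\Theta_r\Theta^\perp=-\int\Delta c\,(\Theta^\perp)^2.$$
For the third, $c'\xi=O_\infty(kh)$ and $\nabla(c'\xi)=O_2(kh/r)$. So (3.7) gives
$$\int c'\xi\phi_t\simeq-\int c'\xi N^\circ=-2\pi\int_0^\infty c'\xi\,(r\xi)'\,dr=\pi\int_0^\infty\Big(\frac{c'}r\Big)'(r\xi)^2dr.$$
There is no boundary term, since $|\xi|\lesssim\delta$ and $rc'\to0$.

In the last two displays, the annulus $L<r<2L$ contributes at most $C_LK^2$ to the final integrals. To see this, note that $e^{-i\gamma}w=1+\varepsilon/V$, so $e^{-i\gamma}w_*-1=O(K)$ in $C^1$ on the annulus. Hence $\phi^\perp$ and $z=e^{-i\phi}(w-w_*)+|w_*|-1$ have $L^2$ norm at most $C_LK$ there. Also $|\xi|\le C_LK$ there.

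For $r>2L$ we use (3.1). The $\xi^2$ term is nonnegative; this is the repulsivity gained from the Darboux transformation. The $\Theta^\perp$ term is bounded by Wirtinger's inequality on circles. Up to negligible terms,
$$\dot I_2\ge\int2cS-\frac12\int_{r>2L}k\,\frac{\Theta_\theta^2}{r^2}.\tag{3.13}$$

**Step 4: the last correction.** Use (3.9), $z_2=\Theta-\phi$, and one integration by parts:
$$\dot I_3\simeq\int b\big(-\nabla z_2\cdot\nabla\Theta+|\nabla z_1|^2+2z_1^2+z_1\phi_t\big)=\int b\big(S-|\nabla\Theta|^2+|\nabla z_1|^2+2z_1^2\big).\tag{3.14}$$

**Step 5: positivity.** The terms containing $S$ cancel in the sum of (3.11)–(3.14). Moreover
$$e^{-i\phi}\nabla w=\nabla z_1+i\nabla\Theta+O_2(m^2),\qquad 2z_1^2=\tfrac12\eta^2+O_1(m^3).$$
So, up to negligible terms,
$$\dot I\ge\int2\nabla X_0[\varepsilon]+2\nabla X[w]+b\big(\tfrac12\eta^2-|\nabla w|^2\big)-\frac12\int_{r>2L}k\frac{|w_\theta|^2}{r^2}.$$
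Note that $\nabla(kx)[v]=a'|v_r|^2+k|v_\theta|^2/r^2$ and $a'\le k$. For $r>2L$, the total integrand is therefore at least $\frac12a'(|\nabla w|^2+\eta^2)$.

For $r\geq1$ we have $|\nabla\varepsilon-e^{-i\gamma}V\nabla w|\lesssim|\varepsilon|$ and $1-\rho^2\lesssim r^{-2}$. So on $L<r<2L$ we may replace $\nabla w$ by $\nabla\varepsilon$ at negligible cost. Since $X_0+X=kx$, the integrand on $B_{2L}$ is then at least $a'|\nabla\varepsilon|^2$. The same comparison and the Gagliardo–Nirenberg inequality give
$$\int_{B_{2L}}We[u]\le C\int_{B_{2L}}W|\nabla\varepsilon|^2+C_LK^2.$$
Using $a'\ge\sigma W$ and (3.5), we find $c_0>0$, independent of $L$ and $A$, such that
$$\dot I\ge(c_0-CL^{-1/2}-C_L\delta)D-C_LKD^{1/2}-C\iota A^{\sigma-1}\delta^3.$$
Fix $L$ large and then take $\delta$ small. Young's inequality and integration over $J$ prove Proposition 5. ∎

## 4. A linear Liouville theorem

Write $v=fV+g\,(iV)$. In the coordinates $(f,g)$,
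$$\mathcal L(f,g)=\Big(-\Delta_\rho g-\frac{2n}{r^2}f_\theta,\ \ \Delta_\rho f-2\rho^2f-\frac{2n}{r^2}g_\theta\Big),\qquad\Delta_\rho=\rho^{-2}\operatorname{div}(\rho^2\nabla\,\cdot\,).$$
We regard $v$ as $\mathbb R^2$-valued and complexify, so that $f$ and $g$ may be complex. The factor $i\lambda$ below refers to this complexification. For $2\le R\le\infty$ put
$$\|v\|_{(R)}^2=\|v\|_{H^1(B_2)}^2+\int_{1<r<R}r^{\sigma-1}\big(|\nabla f|^2+|\nabla g|^2+|f|^2\big)dx.$$
For finite $R$ this norm controls $\|v\|_{H^1(B_R)}$. Every $Z\in\mathcal Z_{\mathbb C}$ satisfies $\mathcal LZ=0$ and $\|Z\|_{(\infty)}<\infty$.

**Proposition 6.** *Let $\lambda\in\mathbb R$, $\|v\|_{(\infty)}<\infty$ and $(i\lambda-\mathcal L)v\in\mathcal Z_{\mathbb C}$. In case (E), assume that $f$ and $g$ are radial. Then $v\in\mathcal Z_{\mathbb C}$.*

In particular, the full linearization at $V_1$ has no embedded $L^2$ eigenvalue. In the equivariant class this consequence is due to [CGP].

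*Proof.* By elliptic regularity, $v$ is smooth. Let $f_\ell,g_\ell$ be the coefficients of $e^{i\ell\theta}$ in $f,g$, and set
$$F=f_\ell,\qquad G=ig_\ell,\qquad \mu=r\rho^2,\qquad \Delta_\ell=\mu^{-1}\partial_r\mu\,\partial_r-\ell^2/r^2.$$
The functions $\rho F$ and $\rho G$ are $C^1$ up to $r=0$. They vanish there unless $|\ell|=n$. The norm bound gives
$$\int_1^\infty r^\sigma\big(|F'|^2+|G'|^2+|F|^2+\ell^2r^{-2}|G|^2\big)dr<\infty.\tag{4.1}$$
The homogeneous equation $(i\lambda-\mathcal L)v=0$ becomes
$$\Delta_\ell F=2\rho^2F+\Lambda G,\qquad\Delta_\ell G=\Lambda F,\qquad\Lambda=\lambda+2n\ell/r^2.\tag{4.2}$$
This system has real coefficients, so it suffices to consider real solutions.

**A ground-state identity.** The following is a variant of the identities used for the static problem in [M, dPFK]. Suppose $n=1$ and $\ell\le-1$, and put $\kappa=2|\ell|/r^2$. Let
$$(F_0,G_0)=(\rho'/\rho,\,1/r)\ \text{ if }\ell=-1,\qquad (F_0,G_0)=(1,1)\ \text{ if }\ell\le-2.$$
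These positive functions satisfy
$$\Delta_\ell F_0\le2\rho^2F_0-\kappa G_0,\qquad\Delta_\ell G_0\le-\kappa F_0.$$
For $\ell=-1$ equality holds, since $(F_0,G_0)$ is the translation mode. For $\ell\le-2$ the inequalities say that $\ell^2\ge2|\ell|$.

For a solution of (4.2), put
$$P=F/F_0,\qquad Q=G/G_0,\qquad \mathcal W=\mu(F_0^2PP'+G_0^2QQ').$$
Then
$$\mathcal W'\ge\mu\big(F_0^2P'^2+G_0^2Q'^2\big)+\mu F_0G_0\big(\kappa(P^2+Q^2)+2\Lambda PQ\big).\tag{4.3}$$
Also $\mathcal W(0+)=0$. Indeed,
$$\mu F_0^2PP'=r(\rho F)(\rho F)'-r(\rho F)^2(\log\rho F_0)',$$
and likewise for $G$. If $\ell=-1$, then $\rho F_0$ and $\rho G_0$ are smooth and positive at $0$. If $\ell\le-2$, then $\rho F$ and $\rho G$ vanish at $0$.

**The case $\lambda\ne0$.** Subtracting an element of $\mathcal Z_{\mathbb C}$ from $v$, we may assume (4.2). We show that every mode vanishes. By the symmetry $(\lambda,\ell,G)\mapsto(-\lambda,-\ell,-G)$, we may assume $\lambda>0$.

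The vector $Y=\sqrt\mu\,(F,G)$ solves
$$Y''=\Big[\begin{pmatrix}2&\lambda\\ \lambda&0\end{pmatrix}+O(r^{-2})\Big]Y.$$
The constant matrix has eigenvalues $\nu_\pm=1\pm\sqrt{1+\lambda^2}$, with eigenvectors $(\nu_\pm,\lambda)$. The associated first-order system thus has four distinct exponents, $\pm\sqrt{\nu_+}$ and $\pm i\sqrt{|\nu_-|}$, and its perturbation is integrable.

By Levinson's theorem [CL, Ch. 3, §8], there is a basis of solutions asymptotic, together with their derivatives, to those of the constant system. Since $\sigma>0$ and $\nu_\pm\neq0$, the $|F|^2$ term in (4.1) excludes the growing and the oscillating components. So a nonzero solution decays exponentially. After a change of sign, it satisfies
$$F,G>0,\qquad F',G'<0\tag{4.4}$$
for large $r$. Where $\Lambda\ge0$ and $F,G>0$, the system gives $(\mu F')'\ge0$ and $(\mu G')'\ge0$. Therefore (4.4) persists inward as long as $\Lambda\ge0$.

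If $\ell\ge0$, then $\Lambda>0$ everywhere. So $\mu F'$ is bounded above by a negative constant near $0$. This gives $\rho F\gtrsim r^{-n}$, contradicting smoothness.

If $\ell\le-1$, we are in case (G), and $\Lambda=\lambda-\kappa$ vanishes at exactly one radius $r_0$. For $r\ge r_0$ we have $\Lambda PQ\ge0$ and $P,Q>0$. For $r<r_0$ we have $|\Lambda|<\kappa$. By (4.3), $\mathcal W$ is nondecreasing, and it is strictly increasing for $r>r_0$. This contradicts $\mathcal W(0+)=\mathcal W(\infty)=0$.

**The case $\lambda=0$.** Taking real and imaginary parts in the complexification, we may assume that $f,g$ are real and
$$-\mathcal Lv=\Gamma\,iV+y\cdot\nabla V,\qquad\Gamma\in\mathbb R,\ y\in\mathbb R^2,$$
with $y=0$ in case (E).

The radial mode satisfies $\Delta_0g_0=0$ and $\Delta_0f_0-2\rho^2f_0=-\Gamma$. Regularity at the origin forces $g_0$ to be constant. Test the second equation against a unit bump moving to infinity; by (4.1), $\Gamma=0$. Then $\mu f_0f_0'$ vanishes at $0$ and is nondecreasing. So $f_0^2$ is nondecreasing, and (4.1) gives $f_0=0$. This completes case (E).

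In case (G), we have $\mathcal L((y\cdot x)\,iV)=-2y\cdot\nabla V$. So $\tilde v=v-\frac12(y\cdot x)\,iV$ solves $\mathcal L\tilde v=0$. It differs from $v$ only in the modes $\pm1$. By reality it suffices to study its modes $\ell\le-1$. For these, $\Lambda=-\kappa$, so $\mathcal W\ge0$ and $\mathcal W'\ge0$ by (4.3).

Let $\ell\le-2$. For large $r$,
$$\mathcal W'=\mu\Big(F'^2+G'^2+\frac{\ell^2}{r^2}(F^2+G^2)+2\rho^2F^2-2\kappa FG\Big)\ge\mu\Big(F'^2+G'^2+\frac{F^2+G^2}{r^2}\Big)\ge\frac2r\mathcal W.$$
If $\mathcal W\not\equiv0$, then $\mathcal W\gtrsim r^2$ at infinity. But (4.1) gives $\int_1^\infty r^{\sigma-2}\mathcal W\,dr<\infty$. Hence $\mathcal W\equiv0$. Then $F=G=0$ for large $r$, and so everywhere.

Let $\ell=-1$. The system becomes
$$(\mu F_0^2P')'=\mu\kappa F_0G_0(P-Q)=-(\mu G_0^2Q')'.$$
Both $\mu F_0^2P'$ and $\mu G_0^2Q'$ vanish at $0$, so their sum is zero. Thus $\mathcal W=\mu F_0^2P'(P-Q)$, and (4.3) gives
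$$\mathcal W'\ge2\sqrt{\kappa G_0/F_0}\;\mathcal W,\qquad\text{where }\ \kappa G_0/F_0=\frac{2\rho}{r^3\rho'}\to2.$$
If $\mathcal W\not\equiv0$, it grows exponentially. This is impossible, since $v$ satisfies (4.1) and $\tilde v-v$ grows linearly. So $\mathcal W\equiv0$, and (4.3) shows that $P=Q$ is constant. The mode is therefore a translation mode.

We have shown $\tilde v\in\mathcal Z$. Since $\|(y\cdot x)\,iV\|_{(\infty)}=\infty$ for $y\ne0$, we get $y=0$ and $v\in\mathcal Z$. ∎

## 5. Proof of the theorems

Keep $L$ and $C_0$ from Proposition 5. Call a complexified function $v$ *admissible* if $\int\chi\,v\cdot Z=0$ for all $Z\in\mathcal Z$ and, in case (E), $f$ and $g$ are radial.

**Lemma 7.** *For every $\epsilon_0>0$ there is $R\ge3L$ such that, for all $\lambda\in\mathbb R$, all $Z\in\mathcal Z_{\mathbb C}$ and all admissible $v\in H^1(B_R)$,*
$$\|v\|^2_{L^2(B_{3L})}\le\epsilon_0\|v\|_{(R)}^2+R\,\|(i\lambda-\mathcal L)v-Z\|^2_{H^{-1}(B_R)}.$$

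*Proof.* Suppose not. Then along a sequence $R\to\infty$ there are $\lambda_R$, $Z_R$ and admissible $v_R$ with
$$\|v_R\|_{L^2(B_{3L})}=1,\qquad\|v_R\|_{(R)}^2\le1/\epsilon_0,\qquad(i\lambda_R-\mathcal L)v_R-Z_R\to0\ \text{ in distributions}.$$
Test against $\chi Z$ for $Z\in\mathcal Z$. The term containing $\lambda_R$ vanishes by admissibility, so $Z_R$ is bounded.

Along a subsequence, $Z_R$ converges, and $v_R\to v$ weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$. The limit is admissible and nonzero, and $\|v\|_{(\infty)}<\infty$.

If $\lambda_R$ is unbounded, dividing the equation by $\lambda_R$ gives $v=0$. Otherwise, Proposition 6 gives $v\in\mathcal Z_{\mathbb C}$, and admissibility gives $v=0$. Both are contradictions. ∎

**Closing the estimate.** Suppose $A\ge\langle R\rangle$. Then $W\ge\frac14\langle r\rangle^{\sigma-1}$ on $B_R$. For $v=\varepsilon$ we have $|\nabla f|^2+|\nabla g|^2=|\nabla w|^2$ and $2f=\eta-|\varepsilon|^2/\rho^2$. Using also (2.4) and Sobolev,
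$$\|\varepsilon\|^2_{(R)}\le(C_1+C_R\delta^2)D,\qquad\|\mathcal R\|^2_{L^2(B_R)}\le C_R\delta^2D,\tag{5.1}$$
where $C_1$ is independent of $R$. Choose $\epsilon_0=1/(4C_0C_1)$, and let $R_0$ be the radius given by Lemma 7.

Let $J$ be a bounded interval. Take a smooth cutoff $\vartheta(t)$ with values in $[0,1]$, equal to $1$ on $J$, supported within distance $1$ of $J$, and with $|\dot\vartheta|\le2$. By (2.3),
$$(\partial_t-\mathcal L)(\vartheta\varepsilon)-\vartheta Z=\dot\vartheta\varepsilon+\vartheta\mathcal R.$$
By (2.2), the Fourier transform in time of $\vartheta\varepsilon$ is admissible at each frequency $\lambda$. Apply Lemma 7, integrate in $\lambda$, and use Plancherel's theorem. With (5.1), and with $D\le\delta^2$ on the two end intervals, this gives
$$\int_JK^2dt\le(\epsilon_0C_1+C_{R_0}\delta^2)\int_JD\,dt+C_{R_0}\delta^2.$$
Insert this into Proposition 5. For $\delta$ small, independently of $A$ and $J$, we obtain
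$$\int_JD\,dt\lesssim\delta^2\big(A^\sigma+\iota|J|A^{\sigma-1}\big)\qquad\text{for all }A\ge\langle R_0\rangle.\tag{5.2}$$

**Proof of Theorem 1.** Here $\iota=0$. Given $R\ge1$, take $A=\langle R_0\rangle+\langle R\rangle$, so that $W\gtrsim R^{\sigma-1}$ on $B_R$. Letting $J$ exhaust $\mathbb R$ in (5.2) gives
$$\int_{\mathbb R}\int_{B_R}e[u]\lesssim R\delta^2.$$
Together with (2.2) and (2.4), this is the stated estimate.

For a nonnegative $\varphi\in C_c^\infty(\mathbb R^2)$, the function $t\mapsto\int\varphi|\varepsilon|^2$ is therefore integrable. By (2.3) its derivative is bounded, so it tends to $0$. Since $\varepsilon$ is bounded in $H^1_{\rm loc}$, it tends to $0$ weakly in $H^1_{\rm loc}$. By interpolation it tends to $0$ strongly in $H^\alpha_{\rm loc}$ for $\alpha<1$, and in $L^p_{\rm loc}$ for $p<\infty$. Then (2.4) gives $\dot\gamma\to0$.

For $2<p<\infty$ and large $R$, Lemma 3 gives, uniformly in time,
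$$\int_{r>R}|N|^p\lesssim\int_{r>R-1}m^p\lesssim\delta^pR^{-(p-2)/2}.$$
Hence $N\to0$ in $L^p(\mathbb R^2)$. ∎

**Proof of Theorem 2.** Take $J=[t_0,t_0+T]$ and $A=\langle R_0\rangle+\langle R\rangle+T$ in (5.2). This gives
$$R^{\sigma-1}\int_J\int_{B_R}e[u]\lesssim\delta^2(R+T)^\sigma,$$
which is the stated estimate.

Let $M(t)=\int\langle x\rangle^{-2}e[u(t)]$. Summing over dyadic $R$ gives $\int_{-T}^TM\,dt\lesssim\delta^2T^\sigma$ for $T\ge1$. Define
$$\mathcal B=\{t: M(t)>\delta^2\langle t\rangle^{-\sigma}\}.$$
Chebyshev's inequality gives $|\mathcal B\cap[-T,T]|\lesssim T^{2\sigma}$, and (2.1) gives the decay outside $\mathcal B$. Finally, $|\dot q|^2\lesssim M$ by (2.4), and the bound on $q$ follows from Cauchy–Schwarz. ∎
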